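\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainlem}[thm]{Main Lemma}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{block}[thm]{}

\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{notation}{Notation and conventions}
\newtheorem*{contents}{Contents}
\newtheorem{stepa}{Step}
\newtheorem{stepb}{Step}

\newcommand{\lto}{\longrightarrow}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bs}{\mathbin{\natural}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
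\DeclareMathOperator{\End}{End}

\begin{document}
\title{\bf Cohomology of Hurwitz spaces\\ below the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite group and $Y$ a fixed smooth projective curve of genus $g$.
We consider the Hurwitz space of $G$-coverings of $Y$ with $n$ branch points,
whose local monodromies lie in conjugacy classes each of which generates $G$.
We prove that each of its components has the rational cohomology of the
configuration space of $Y$ in every degree $j<n$, provided
$g\geq(|G|^2+2)(2j+3)$. The range $j<n$ is the largest possible, and the genus
has to grow at least linearly with $j$. We determine the components for every
$n\geq1$. The same range holds over $\PP^1$ if, in place of large genus, there
are many further branch points which are kept fixed. Over finite fields this
gives square-root cancellation in the count of simple coverings. The proof
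compares the cohomology of one Hurwitz space with the stable cohomology of the
fiber square of the universal one.
\end{abstract}

\section*{Introduction}
Let $Y$ be a smooth, connected, projective complex curve of genus $g$, and let
$\cH^0_{d,n}(Y)$ be the space of degree $d$ coverings of $Y$ with monodromy
group $S_d$ and $n$ simple branch points. It is a finite unramified covering of
the configuration space $Y^{(n)}-\Delta$. Hurwitz \cite{Hu} proved that it is
irreducible when $g=0$. For $g\geq1$ irreducibility was proved by Graber,
Harris and Starr \cite{GHS} when $n\geq2d$, and by Kanev \cite{Ka} when
$n\geq\max\{2,2d-4\}$. Simple coverings were classified up to homeomorphism by
Gabai and Kazez \cite{GK}. Other groups and branching data, with many branch
points, are treated in \cite{FV} and \cite{KK}.

Irreducibility means that the Hurwitz space and the configuration space have
the same $H^0$. One would like to know in which degrees they have the same
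cohomology. This question governs the error term when coverings are counted
over finite fields. It was first attacked by Ellenberg, Venkatesh and Westerland
\cite{EVW}. Landesman and Levy \cite{LL1}, \cite{LL2} computed the rational
homology of Hurwitz spaces, for all finite groups and over punctured curves of
any genus, in degrees $j<(n-J)/I$, where $I$ and $J$ depend on the group. For
recent work on the slope over $\PP^1$ see \cite{Ma}. In degree $n$, the complex
dimension, the Euler characteristic forces extra classes. So the most one can
hope for is the range $j<n$ of a Lefschetz theorem.

We show that this full range is attained over every curve of large genus. Let
$G$ be a finite group, let $D\subset Y$ be a finite set and let $U=Y-D$.
Consider the connected $G$-coverings with prescribed local monodromies at $D$
and at $n$ ordered moving points of $U$. Assume that the conjugacy class at each
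moving point generates $G$. Let $Z$ be a component of the corresponding Hurwitz
space and let $F_n(U)$ be the ordered configuration space. Our main result is
that
\begin{equation}\label{e.main}
H^j(F_n(U),\Q)\lto H^j(Z,\Q)\quad\text{is an isomorphism for } j<n
\end{equation}
in each of the following two cases:
\begin{itemize}
\item $g\geq(|G|^2+2)(2j+3)$, with arbitrary branching at $D$
(cf. Theorem~\ref{t.genus});
\item $Y=\PP^1$, all local monodromies except possibly that at one point of $D$
lie in the same class, and $\#D\geq C(G)(j+1)$ (cf. Theorem~\ref{t.line}).
\end{itemize}
Neither bound depends on $n$. In the first case we also count the components,
down to $n=1$ (cf. Theorem~\ref{t.comp}). We show that \eqref{e.main} fails for
$j=n$, and that a bound on $g$ which is linear in $j$ is necessary (cf.
Remarks~\ref{r.top} and \ref{r.lin}). We have not tried to optimize the
dependence on $G$. Over $\Fq$ we deduce that the number of simple coverings
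equals the number of possible branch divisors, up to an error of order $q^{n/2}$
(cf. Theorem~\ref{t.count}).

We do not stabilize with respect to $n$. We let $U$ vary in its moduli space and
take the fiber square of the universal Hurwitz space. By Hodge theory, an
unexpected class of least degree $j$ on one fiber produces an unexpected class
of degree $2j$ on the fiber square. We stratify the fiber square by the
coincidences between the two sets of branch points. A stratum contributes
nothing in low degrees as long as one branch point is left unmatched, and the
remaining strata have codimension $n$. Hence $j\geq n$. This is Main
Lemma~\ref{l.main}. It is a topological form of estimating an error term by its
second moment, in the spirit of the use of tensor powers by Rankin and Deligne.

The lemma needs two inputs. The first is that moving a single branch point
already reaches every covering in a component. We prove this with the braid
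moves of \cite{Ka}. The second is the stable cohomology of the strata. Over
$\PP^1$ it is given by a theorem of Landesman and Levy. In large genus we derive
it in Section~\ref{s.stab} from the work of Harer \cite{Ha}, Madsen and Weiss
\cite{MW}, Galatius and Randal-Williams \cite{GRW} and Putman \cite{Pu1}. The
analogous statement for level structures is due to Putman \cite{Pu2}.

\begin{notation}
The base field is $\mathbb{C}$, except in Section~\ref{s.fq}. Homology and
cohomology have rational coefficients unless others are indicated. We let
$x^h=h^{-1}xh$. For a compact surface $S$ we denote by $\Mod(S)$ the mapping
class group relative to $\partial S$. We denote by $\PMod_{g,r}$ the pure
mapping class group of genus $g$ with $r$ punctures; it is the fundamental group
of the moduli stack $M_{g,r}$. We often use that a finite covering induces an
injection on rational cohomology.
\end{notation}

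\begin{contents}
1. Braid moves,\;
2. The main lemma,\;
3. Stabilizers of coverings,\;
4. The case of large genus,\;
5. The case $Y=\PP^1$,\;
6. Simple coverings over finite fields.
\end{contents}

\section{Braid moves}\label{s.braid}

\begin{block}\label{b.data}
We fix a finite group $G\neq1$, a set $D=\{z_1,\ldots,z_s\}\subset Y$ with
$s\geq0$, and conjugacy classes $c_1,\ldots,c_n,e_1,\ldots,e_s$ of $G$ with
$n\geq1$. \emph{We assume throughout that each $c_i$ generates $G$.} Let $U=Y-D$.
Given $b=(b_1,\ldots,b_n)\in F_n(U)$, let $\cN$ be the set of epimorphisms
\[
\pi_1(U-\{b_1,\ldots,b_n\})\lto G,
\]
taken modulo inner automorphisms, with local monodromy in $c_i$ at $b_i$ and in
$e_k$ at $z_k$. These sets are the fibers of a finite unramified covering
$\cH\to F_n(U)$, the \emph{Hurwitz space}. It is a smooth algebraic variety. Its
components correspond to the orbits on $\cN$ of the pure braid group
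$P_n(U)=\pi_1(F_n(U),b)$. We denote by $K_i\subset P_n(U)$ the subgroup of braids
in which only $b_i$ moves.
\end{block}

\begin{block}\label{b.surf}
Let $\Lambda$ be a finite group. A \emph{$\Lambda$-surface} is a compact,
connected, oriented surface $S$ with $\partial S\neq\emptyset$, together with a
principal $\Lambda$-bundle whose total space is connected. Isomorphisms of
$\Lambda$-surfaces are required to be the identity on the boundary and on the
bundle over it.

Let $W$ be a surface with one boundary circle and a principal $\Lambda$-bundle,
possibly disconnected, which is trivialized over $\partial W$. Choose an interval
$I\subset\partial S$ and a section over it. The boundary connected sum $S\bs W$
along $I$ is a $\Lambda$-surface with the same boundary data as $S$. For
$x\in\Lambda$ let $T_x$ be the one-holed torus whose standard generators have
monodromies $x$ and $1$. We call $T=T_1$ the \emph{trivial torus}, and write
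$S\bs T^N$ for the sum with $N$ copies of it.

A \emph{tube} on $S$ consists of two distinct interior points, its feet, and an
isomorphism between the fibers over them. Removing small discs around the feet
and gluing in a cylinder, one obtains from a tube $t$ a $\Lambda$-surface $S_t$.
\end{block}

Parts (i) and (iii) of the next lemma are the versions with boundary of results
of Dunfield and Thurston \cite[Proposition~6.16]{DT} and of Livingston \cite{Li}.

\begin{lem}\label{l.tubes}
\begin{enumerate}
\item[(i)] A principal $\Lambda$-bundle on a surface of genus $>|\Lambda|$ is
trivial over some embedded one-holed torus. So a $\Lambda$-surface of genus
$>|\Lambda|$ has the form $S'\bs T$.
\item[(ii)] The space of tubes on a $\Lambda$-surface $S$ is connected. Hence
$S_t\cong S\bs T$ for every tube $t$. In particular $S\bs T_x\cong S\bs T$ for
every $x\in\Lambda$.
\item[(iii)] Let $S,S'$ be $\Lambda$-surfaces with the same boundary data. Suppose
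that the closed surface obtained by gluing $S$ to the mirror image of $S'$
represents $0$ in $H_2(\Lambda,\Z)$. Then $S\bs T^N\cong S'\bs T^{N'}$ for some
$N,N'$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take a maximal system $\alpha_1,\ldots,\alpha_k$, $k\geq0$, of disjoint simple
closed curves with trivial monodromy and connected complement. Complete it to a
standard system $\alpha_i,\beta_i$. Orient the $\beta_i$ so that each product
$\beta_{u+1}\cdots\beta_v$ is represented by a simple closed curve, which meets
each of $\alpha_{u+1},\ldots,\alpha_v$ once and misses the other $\alpha_i$. Two
of the products $\beta_1\cdots\beta_v$ have the same monodromy, so one such curve
has trivial monodromy. By maximality $u<k$. A neighborhood of the union of this
curve with $\alpha_{u+1}$ is the required torus.

(ii) The tubes form a covering space of the connected space of pairs of feet.
Moving one foot along a loop changes the isomorphism of fibers by the monodromy of
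the loop, which is an arbitrary element of $\Lambda$. So this covering is
connected. By isotopy extension, a path of tubes yields isomorphisms between the
surfaces $S_t$. Tubes with both feet near $I$ give the surfaces $S\bs T_x$.

(iii) Oriented bordism and integral homology agree in dimension $2$. So there is a
connected cobordism from $S$ to $S'$, trivial along the boundary, over which the
bundle extends. It has a handle decomposition with handles of index $1$ and $2$
only. The middle level is obtained from each of $S$ and $S'$ by attaching tubes.
Now apply (ii).
\end{proof}

\begin{pro}\label{p.push}
Suppose that $g\geq2|G|^2$. Then for every $i$ the groups $K_i$, $P_n(U)$ and
$\PMod_{g,n+s}$ have the same orbits on $\cN$.
\end{pro}

\begin{proof}
We may take $i=1$. Let $r=n+s$. By Birman's exact sequence, $K_1$ is normal in
$\PMod_{g,r}$ with quotient $\PMod_{g,r-1}$. It suffices to find, in each
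$\PMod_{g,r}$-orbit, one $K_1$-orbit which is fixed by a set of generators of the
quotient.

Call the sum of the tori $T_x$, $x\in G$, a \emph{batch}. Let $W$ be the sum of
$|G|-1$ batches. Its genus is $h=|G|(|G|-1)$, and $g\geq2h+|G|$. The group
$\PMod_{g,r-1}$ is generated by the Dehn twists about a chain of $2g$
nonseparating curves and about finitely many further nonseparating curves, each of
which meets only one curve of the chain \cite[\S4.4]{FM}. Let $\Sigma,\Sigma'$ be
regular neighborhoods of two subchains of length $2h$ which are separated by two
curves of the chain. They have genus $h$ and one boundary circle, and every
generating curve misses one of them. We choose the curves and the subsurfaces
disjoint from $b_1$.

By Lemma~\ref{l.tubes}(i) we can split off $2h$ trivial tori from any covering. By
Lemma~\ref{l.tubes}(ii) we can replace them by two copies of $W$. So every
$\PMod_{g,r}$-orbit contains an element $\rho$ whose restrictions to $\Sigma$ and
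to $\Sigma'$ are both copies of $W$.

Let $\gamma$ be a generating curve, disjoint say from $\Sigma$. Choose standard
generators of the fundamental group such that $\alpha_1$ is freely homotopic to
$\gamma$ and the last $h$ handles are the tori of $W$ in $\Sigma$. Let
$(t_1,\ldots,t_r;\lambda_1,\mu_1,\ldots,\lambda_g,\mu_g)$ be the Hurwitz system of
$\rho$ and let $u_k=[\lambda_1,\mu_1]\cdots[\lambda_k,\mu_k]$. By
\cite[Theorem~1.8 and Corollary~1.9]{Ka} the group $K_1$ contains the following
moves, which leave the entries not mentioned unchanged.
\begin{itemize}
\item The move $\tau''_{11}$ replaces $\lambda_1$ by $t_1^{-1}\lambda_1$, and
$t_1$ by a conjugate.
\item The move $\rho''_{1k}$ changes $\mu_k$ and replaces $t_1$ by $t_1^a$, where
$a=u_{k-1}[\lambda_k,\mu_k]\lambda_k^{-1}u_{k-1}^{-1}$.
\end{itemize}
Let $k$ run over a batch which has not yet been used. Then $\mu_k=1$, the element
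$u_{k-1}$ does not depend on $k$, and $\lambda_k$ runs over $G$. So $a$ runs over
$G$, and one move turns $t_1$ into any prescribed element of $c_1$. We then apply
$\tau''_{11}$. Since $\lambda_1$ is a product of at most $|G|-1$ elements of
$c_1$, we reach $\lambda_1=1$ after using at most $|G|-1$ batches.

Thus the $K_1$-orbit of $\rho$ contains a covering with trivial monodromy along
$\gamma$. The Dehn twist about $\gamma$ fixes this covering. Since $K_1$ is
normal, the twist fixes the whole $K_1$-orbit.
\end{proof}

\begin{pro}\label{p.line}
There is a number $s_0(G)$ with the following property. Suppose that $Y=\PP^1$,
$s\geq s_0(G)$ and $c_1=\cdots=c_n=e_1=\cdots=e_{s-1}=c$. Then for every $i$ the
groups $K_i$, $P_n(U)$ and $\PMod_{0,n+s}$ have the same orbits on $\cN$.
\end{pro}

\begin{proof}
Let $z_s=\infty$ and $N=n+s-1$. The elements of $\cN$ are represented by tuples in
$c^N$ which generate $G$. We put $b_i$ in the first place. Let $B'$ be the
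subgroup of Artin's group $B_N$ consisting of the braids which return the first
point to its place. It contains the pure braid group, which maps onto
$\PMod_{0,n+s}$. The subgroup $K_i$ is normal in $B'$ with quotient $B_{N-1}$. As
before, it suffices to find in each $B'$-orbit a $K_i$-orbit fixed by the standard
generators of $B_{N-1}$.

Call a string of consecutive entries a \emph{reservoir} if every sequence of at
most $|G|$ elements of $c$ occurs in it as a subsequence. We claim that for large
$N$ every $B'$-orbit contains a tuple with $2|G|+2$ disjoint reservoirs, none
containing the first entry. The argument is that of Conway and Parker (cf.
\cite[Appendix]{FV}). Some $y\in c$ occurs many times, and its copies may be moved
unchanged to the right end. Keep one copy aside and group the others into blocks
whose length is the order of $y$. The entries outside the blocks generate $G$. A
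block has product $1$, so it can be conjugated by any of these entries without
changing the rest of the tuple. Hence each block may be replaced by
$(x,\ldots,x)$ with any $x\in c$. This proves the claim.

Let $t$ be the entry of the moving point. When it passes a neighboring entry $w$,
in either direction, there are two choices:
\begin{itemize}
\item[(1)] $w$ is unchanged and $t$ is conjugated by $w^{\pm1}$;
\item[(2)] $t$ is unchanged and $w$ is conjugated by $t^{\mp1}$.
\end{itemize}
The sign depends only on the direction. Consider the generator of $B_{N-1}$ which
exchanges two adjacent entries $u,v$. At least $|G|$ reservoirs lie on one side of
this pair. Using (1), bring the moving point to the far end of an unused reservoir
on that side. Return through the reservoir, using (1) at a chosen subsequence and
(2) elsewhere. This conjugates $t$ by an arbitrary element of $G$. Continue up to
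$u$ using (1), which conjugates $t$ by an element independent of the subsequence.
So $t$ arrives with any prescribed value in $c$. Now pass $u$ using (2).

After at most $|G|$ such rounds, $u$ has become equal to $v$, while $v$ has not
changed. Bring the moving point back to the first place using (1). The resulting
tuple lies in the same $K_i$-orbit and is fixed by the generator.
\end{proof}

\section{The main lemma}\label{s.main}

\begin{block}\label{b.fam}
Let $B$ be a smooth connected variety, or the stack $M_{g,s}$ with $g\geq3$.
Consider a family of curves over $B$, obtained from a smooth projective family by
removing a divisor which is \'etale over $B$. Let $U$ be one of its fibers. Let
$\bF\to B$ be the relative space of ordered configurations of $n$ points. It is a
topological fiber bundle with fiber $F_n(U)$.

A point of $\bF\times_B\bF$ is a pair of configurations $b,b'$ on the same curve.
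It determines the partial matching $\nu=\{(i,i'):b_i=b'_{i'}\}$. The points with a
given matching $\nu$ form a smooth locally closed stratum $\bF_\nu$ of codimension
$\#\nu$. This stratum is the relative space of ordered configurations of
$2n-\#\nu$ points.
\end{block}

\begin{lem}\label{l.dual}
Let $\bH\to\bF$ be a finite unramified covering and let $\cH$ be the fiber of
$\bH\to B$. Every irreducible $\Q[\pi_1(B)]$-submodule of $H^i(\cH)$ is isomorphic
to its dual.
\end{lem}

\begin{proof}
The covering is algebraic by Riemann's existence theorem. We may replace $B$ by a
dense open subvariety, since the fundamental group of the latter maps onto
$\pi_1(B)$. By resolution of singularities and generic smoothness we may then
assume that $\bH$ is the complement of a relative simple normal crossing divisor
in a smooth projective family over $B$. The weight spectral sequence
\cite[3.2]{De1} shows that every composition factor of $H^i(\cH)$ occurs in the
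monodromy representation $E$ on the cohomology of some smooth projective family
over $B$.

Such an $E$ is semisimple \cite[4.2.6]{De1}, and it is a Hodge structure with a
monodromy-invariant polarization. By the theorem of the fixed part
\cite[4.1.2]{De1}, the algebra $A=\End_{\pi_1(B)}(E)$ is a Hodge substructure of
$\End(E)$. The circle group which defines the Hodge structure acts on
$A\otimes\mathbb{R}$ by algebra automorphisms. Being connected, it fixes the
finitely many central idempotents. So each isotypic component of $E$ is a Hodge
substructure, and the polarization is nondegenerate on it. Each isotypic component
is therefore self-dual, and so is its irreducible constituent.
\end{proof}

\begin{mainlem}\label{l.main}
Let $\bH\to\bF$ be a finite unramified covering with fiber $\cN$, and let
$\cH\to F_n(U)$ be its restriction. Let $j<n$. Assume the following.
\begin{enumerate}
\item[(a)] For every $i$ the groups $K_i$ and $P_n(U)$ have the same orbits on
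$\cN$.
\item[(b)] Let $\#\nu<n$ and let $Z'$ be a connected component of the restriction
of $\bH\times_B\bH$ to $\bF_\nu$. Then $H^k(\bF_\nu)\to H^k(Z')$ is bijective for
$k\leq2j$.
\end{enumerate}
Then for every component $Z$ of $\cH$ the map $H^k(F_n(U))\to H^k(Z)$ is bijective
for $k\leq j$.
\end{mainlem}

\begin{proof}
Let $\cM\subset\Q^{\cN}$ be the space of functions whose sum over each
$P_n(U)$-orbit is zero. The image of $P_n(U)$ is normal in $\pi_1(\bF)$, so $\cM$
is a local system on $\bF$. We have
\[
H^k(\cH)\ =\ \Bigl(\bigoplus_Z H^k(F_n(U))\Bigr)\oplus H^k(F_n(U),\cM).
\]
We must show that the last summand vanishes for $k\leq j$. Let $\cM\boxtimes\cM$
be the tensor product of the two pull-backs of $\cM$ to $\bF\times_B\bF$.

\begin{stepa}
\emph{If $\#\nu<n$, then $H^k(\bF_\nu,\cM\boxtimes\cM)=0$ for $k\leq2j$.} Some
point $b_i$ of the first configuration is unmatched. Consider the loops in
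$\bF_\nu$ in which only $b_i$ moves. They act trivially on the second factor. They
act on the first factor through the whole of $K_i$, since a loop can be deformed
so as to avoid finitely many more points. By (a) we have $\cM^{K_i}=0$. Hence
$\cM\boxtimes\cM$ has no nonzero invariants on $\bF_\nu$.

The local system $\Q^{\cN\times\cN}$ on $\bF_\nu$ has finite monodromy. It is thus
the direct sum of its constant part and a unique complement, and
$\cM\boxtimes\cM$ is a direct summand of that complement. By (b) the complement
has no cohomology in degrees $\leq2j$.
\end{stepa}

\begin{stepa}\label{st.two}
\emph{We have $H^k(\bF\times_B\bF,\cM\boxtimes\cM)=0$ for $k\leq2j$.} By the Gysin
sequences of the stratification, the dimension of this group is at most
\[
\sum_\nu\dim H^{k-2\#\nu}(\bF_\nu,\cM\boxtimes\cM).
\]
The terms with $\#\nu<n$ vanish by the preceding step. Those with $\#\nu=n$ vanish
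because $k<2n$.
\end{stepa}

\begin{stepa}
Suppose that $V=H^k(F_n(U),\cM)\neq0$ for some $k\leq j$, and take the least such
$k$. By the K\"unneth formula the cohomology of $F_n(U)\times F_n(U)$ with
coefficients in $\cM\boxtimes\cM$ vanishes below degree $2k$, and equals
$V\otimes V$ in degree $2k$. The Leray spectral sequence over $B$ gives
\[
H^{2k}(\bF\times_B\bF,\cM\boxtimes\cM)\ =\ (V\otimes V)^{\pi_1(B)}.
\]
Let $V_0\subset V$ be an irreducible submodule. It is self-dual by
Lemma~\ref{l.dual}, so $V_0\otimes V_0$ contains a nonzero invariant. This
contradicts Step~\ref{st.two}.
\end{stepa}
The proof is complete.
\end{proof}

\section{Stabilizers of coverings}\label{s.stab}
In this section we establish what is needed for Condition~(b) in large genus. For
a $\Lambda$-surface $S$, let $\Gamma(S)\subset\Mod(S)$ be the group of classes
which lift to automorphisms of the bundle equal to the identity over $\partial S$.
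The boundary bundle has finitely many extensions to $S$, so $\Gamma(S)$ has finite
index. In particular $H_k(\Gamma(S))$ is finite dimensional and maps onto
$H_k(\Mod(S))$.

\begin{thm}\label{t.stab}
If $S$ is a $\Lambda$-surface of genus $g\geq(|\Lambda|+2)(k+3)$, then the map
$H_k(\Gamma(S))\to H_k(\Mod(S))$ is bijective.
\end{thm}

\begin{block}\label{b.known}
We shall use the following known results.

(H) An embedding of connected surfaces with nonempty boundary and of genus
$\geq3k+3$ induces an isomorphism on $H_k$ of the mapping class groups \cite{Ha}.
We denote by $m_k$ the dimension of this stable group.

(P) Let $I\subset\partial S$ be a finite union of disjoint open intervals. A
\emph{tethered subsurface of genus $a$} is an embedding in $S$ of the genus $a$
surface with one boundary circle, together with an arc joining its boundary to
$I$. Let $\cT_a(S,I)$ be the complex whose simplices are the systems of isotopy
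classes of these which can be realized disjointly. If $k\geq-1$ and $S$ has genus
at least $(a+1)k+2a+1$, then $\cT_a(S,I)$ is $k$-connected
\cite[Theorem~D]{Pu1}.

(GRW) Let $W$ run over the isomorphism classes of connected surfaces with one
boundary circle and a principal $\Lambda$-bundle trivialized over it. Up to
homotopy, $\mathcal{D}=\coprod_WB\Gamma(W)$ is a homotopy commutative monoid under
$\bs$, and
\[
H_*(\mathcal{D})[\pi_0(\mathcal{D})^{-1}]\ \cong\
H_*\bigl(\Omega^\infty(MTSO(2)\wedge B\Lambda_+)\bigr)
\]
\cite[Theorems A, B and \S1.1]{GRW}. The space $B\Lambda$ is rationally acyclic.
So by \cite{MW} each component of this infinite loop space has $k$-th Betti
number $m_k$.
\end{block}

The next lemma is Quillen's usual argument.

\begin{lem}\label{l.quillen}
Let $\Gamma$ act on a $k$-connected simplicial complex. Suppose that the vertices
of each simplex are ordered, compatibly with faces and with the action, and that
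there is exactly one orbit of $p$-simplices for each $p\leq k+2$. Suppose that
$H_q(\Gamma_\sigma)\to H_q(\Gamma)$ is bijective whenever $q<k$ and
$\dim\sigma\leq k+2-q$. Then $H_k(\Gamma_v)\to H_k(\Gamma)$ is surjective for
every vertex $v$. It is bijective if, for some edge $(v,w)$, an element of
$\Gamma$ which commutes with the stabilizer of the edge takes $v$ to $w$.
\end{lem}

\begin{proof}
There is a spectral sequence with $E^1_{p,q}=H_q(\Gamma_{\sigma_p})$ for
$0\leq p\leq k+2$ and $E^1_{-1,q}=H_q(\Gamma)$, which converges to zero for
$p+q\leq k$. In the rows $q<k$ the differentials $d^1$ are alternately bijective
and zero in the given range. So $E^2_{p,q}=0$ when $q<k$ and $p+q\leq k+1$.
Therefore $E^1_{1,k}\to E^1_{0,k}\to E^1_{-1,k}\to0$ is exact. The last hypothesis
makes the two face maps $E^1_{1,k}\to E^1_{0,k}$ equal, so that the first arrow is
zero.
\end{proof}

For one boundary circle the first statement of the next proposition is contained
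in \cite[Theorem~C]{Pu1}, whose proof we follow.

\begin{pro}\label{p.torus}
Let $S=S'\bs T$ be a $\Lambda$-surface of genus $g\geq(|\Lambda|+2)(k+3)$, where
$k\geq0$. Then $H_k(\Gamma(S'))\to H_k(\Gamma(S))$ is bijective. If also
$S\cong S''\bs T$, then $S''\cong S'$.
\end{pro}

\begin{proof}
Let $a=|\Lambda|+1$ and let $I$ be the interval along which the sum is formed. Let
$\cT^0(S)\subset\cT_1(S,I)$ be the full subcomplex spanned by the tori over which
the bundle is trivial. We claim that it is $k$-connected if $g\geq(a+1)k+2a+1$.

Let $\mathcal{X}$ be the complex of disjoint systems of vertices of $\cT^0(S)$ and
of $\cT_a(S,I)$. Let $\sigma$ be a $p$-simplex of $\cT^0(S)$. The part of its link
which lies in $\cT_a(S,I)$ is the complex $\cT_a$ of the complement $S_\sigma$ of
$\sigma$. This surface has genus $g-p-1$, so that complex is $(k-p-1)$-connected
by (P). By the link argument \cite[\S2.1]{HV}, the pair
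$(\mathcal{X},\cT_a(S,I))$ is $k$-connected. Hence $\mathcal{X}$ is $k$-connected,
again by (P). By Lemma~\ref{l.tubes}(i) we may choose a trivial torus inside each
vertex of $\cT_a(S,I)$ and prolong the tether to it. This is a simplicial
retraction $\mathcal{X}\to\cT^0(S)$, and the claim follows.

Order the vertices of each simplex along $I$. The stabilizer of $\sigma$ in
$\Gamma(S)$ is $\Gamma(S_\sigma)$, and $S=S_\sigma\bs T^{p+1}$. Let $(v,w)$ be an
edge. A neighborhood of $I\cup v\cup w$ is a genus $2$ surface with one boundary
circle, over which the bundle is trivial. Some mapping class supported there takes
$v$ to $w$. It belongs to $\Gamma(S)$ and commutes with the stabilizer of the
edge. Hence $\Gamma(S)$ is transitive on vertices as soon as $\cT^0(S)$ is
connected, and in particular when $g\geq2a+1$. This proves the last statement.
Matching the first vertices of two simplices and passing to the complement, we
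obtain by induction transitivity on $p$-simplices for $p\leq k+2$.

We now apply Lemma~\ref{l.quillen}, arguing by induction on $k$. Its hypothesis in
degree $q<k$ holds because $g-(k+2-q)\geq(|\Lambda|+2)(q+3)$.
\end{proof}

Let $\Gamma_\infty(S)=\bigcup_N\Gamma(S\bs T^N)$ and let
$m_k(S)=\dim H_k(\Gamma_\infty(S))$. By Proposition~\ref{p.torus} and
Lemma~\ref{l.tubes}(ii), this number is finite and does not depend on the interval
along which the tori are attached.

\begin{pro}\label{p.arc}
Assume Theorem~\ref{t.stab} in all degrees $<k$. Let $S$ be a $\Lambda$-surface,
and let $a$ be a properly embedded arc such that the cut surface $S-a$ is again a
$\Lambda$-surface. Then $H_k(\Gamma_\infty(S-a))\to H_k(\Gamma_\infty(S))$ is
surjective.
\end{pro}

\begin{proof}
Let $J_0,J_1\subset\partial S$ be small intervals around the ends of $a$, with the
boundary orientation. The tori are attached away from them. Choose sections over
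$J_0$ and $J_1$ which correspond to each other by transport along $a$. Call an arc
from $J_0$ to $J_1$ \emph{admissible} if it transports the first section to the
second.

We define a complex $X(S)$, a variant of the arc complexes of \cite{Ha}. Its
simplices are the isotopy classes of systems of disjoint admissible arcs with two
properties: the ends occur in opposite orders on $J_0$ and $J_1$, as they do for
parallel copies of one arc; and the cut surface is a $\Lambda$-surface. Vertices
are ordered along $J_0$. Let $X$ be the direct limit of the $X(S\bs T^N)$. The
group $\Gamma_\infty(S)$ acts on $X$, and the stabilizer of $\sigma$ is
$\Gamma_\infty(S-\sigma)$.

\begin{stepb}\label{st.contr}
\emph{$X$ is nonempty and contractible.} We prove this for any $\Lambda$-surface,
any $J_0,J_1$ and any sections. It suffices to show that for a finite subcomplex
$K\subset X(S)$ the map $K\to X(S\bs T)$ extends to the cone on $K$. Represent the
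vertices of $K$ by arcs in minimal and general position, so that each simplex is
represented by disjoint arcs. A tube $t$ whose feet avoid these arcs gives a
simplicial map $\iota_t:K\to X(S_t)$. Our map is $\iota_{t_0}$, for a tube $t_0$
with both feet near the attaching interval.

Let $t_1$ be the tube which has one foot near the beginning of $J_0$, has the
other near the end of $J_1$, and identifies the two sections. The arc which goes
from $J_0$ straight to the first foot, over the tube, and straight to $J_1$ is
admissible. Cutting $S_{t_1}$ along it and along a simplex $\sigma$ of $K$ gives
$S-\sigma$ with a strip attached. So $\iota_{t_1}$ extends to the cone, with this
arc as apex.

Join $t_0$ to $t_1$ by a generic path, using Lemma~\ref{l.tubes}(ii), and identify
the surfaces $S_t$ along it. The map $\iota_t$ changes only when one foot crosses
one arc $w$. The image of $w$ then changes from $w'$ to $w''$, where $w'$ and
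$w''$ are the parallel copies of $w$ which pass on the two sides of the foot. Let
$\sigma$ be a simplex containing $w$. Cut $S_t$ along $w'$, $w''$ and the other
arcs of $\sigma$. The result is $S-\sigma$ joined by the tube to the thin disc
between $w'$ and $w''$, and this is a $\Lambda$-surface. So the maps before and
after the crossing are contiguous. Hence $\iota_{t_0}$ is homotopic to
$\iota_{t_1}$.
\end{stepb}

\begin{stepb}
\emph{$\Gamma_\infty(S)$ is transitive on the $p$-simplices of $X$ for every $p$.}
Let $w,w'$ span an edge. Apply Step~\ref{st.contr} to the surface cut along both.
We find an admissible arc $w''$, disjoint from $w$ and $w'$, which precedes them
on both $J_0$ and $J_1$. A neighborhood of $J_0\cup J_1\cup w\cup w''$ is an
annulus with $J_0$ and $J_1$ on different boundary circles. A Dehn twist in it
takes $w$ to $w''$ (cf. \cite{HVW}). The bundle is trivial on the annulus, so the
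twist lies in $\Gamma_\infty(S)$. The same applies to $w'$. As $X$ is connected,
the action is transitive on vertices. For $p>0$ match the first arcs, cut along
them and use induction.
\end{stepb}

For $q<k$ the map $H_q(\Gamma_\infty(S-\sigma))\to H_q(\Gamma_\infty(S))$ is
bijective, by Theorem~\ref{t.stab} in degree $q$ and by (H). So
Lemma~\ref{l.quillen} applies to the vertex $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.stab}]
We argue by induction on $k$. By Proposition~\ref{p.torus} and (H) it suffices to
show that $m_k(S)\leq m_k$ for every $\Lambda$-surface $S$.

Let $W$ be as in (GRW) and let $\overline{W}$ be its mirror image. One obtains
$S\bs W$ from $S$ by attaching strips. So by Proposition~\ref{p.arc} the maps
\[
H_k(\Gamma_\infty(S))\lto H_k(\Gamma_\infty(S\bs W))\lto
H_k(\Gamma_\infty(S\bs W\bs\overline{W}))
\]
are surjective. The outer groups have the same finite dimension by
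Lemma~\ref{l.tubes}(iii). Hence the first map is bijective.

Let $S_0$ be the sum of the tori $T_x$, $x\in\Lambda$. It is a $\Lambda$-surface
with one boundary circle, over which the bundle is trivial. Let $W_1,W_2,\ldots$
be a sequence in which every element of $\pi_0(\mathcal{D})$ occurs infinitely
often. By (GRW) the direct limit of the groups
$H_k(\Gamma_\infty(S_0\bs W_1\bs\cdots\bs W_N))$ has dimension $m_k$. All maps in
this system are bijective, so $m_k(S_0)=m_k$.

For an arbitrary $S$ we have $S\bs T^{|\Lambda|}\cong S\bs S_0$ by
Lemma~\ref{l.tubes}(ii). This surface is obtained from $S_0$ by attaching strips.
Proposition~\ref{p.arc} gives $m_k(S)\leq m_k(S_0)=m_k$.
\end{proof}

\begin{cor}\label{c.stab}
Let $\rho$ be a homomorphism to a finite group $G'$ from the fundamental group of
a genus $g$ surface with $r\geq1$ punctures. Let $\Gamma\subset\PMod_{g,r}$ be the
stabilizer of its conjugacy class. If $g\geq(|G'|+2)(k+3)$, then
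$H^i(\PMod_{g,r})\to H^i(\Gamma)$ is bijective for $i\leq k$.
\end{cor}

\begin{proof}
Let $\Lambda$ be the image of $\rho$. Removing discs around the punctures, we
obtain a $\Lambda$-surface $S$ and a surjection $\Mod(S)\to\PMod_{g,r}$ with
central kernel $\Z^r$. The preimage of $\Gamma$ contains $\Gamma(S)$. Let
$E=\Q[\PMod_{g,r}/\Gamma]/\Q$. By Theorem~\ref{t.stab} and Shapiro's lemma,
$H^i(\Mod(S),E)=0$ for $i\leq k$. The Hochschild--Serre spectral sequence has
terms $H^p(\PMod_{g,r},E)\otimes H^q(\Z^r)$. So the lowest nonzero group
$H^p(\PMod_{g,r},E)$ survives in $H^p(\Mod(S),E)$, and therefore $p>k$.
\end{proof}

\section{The case of large genus}\label{s.genus}
We return to the data of \ref{b.data}.

\begin{thm}\label{t.genus}
Let $j<n$ and suppose that $g\geq(|G|^2+2)(2j+3)$. Then for every component $Z$ of
$\cH$ the map $H^j(F_n(U))\to H^j(Z)$ is an isomorphism.
\end{thm}

\begin{proof}
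Let $B=M_{g,s}$, so that $\bF=M_{g,n+s}$. The action of $\PMod_{g,n+s}$ on $\cN$
defines a covering $\bH\to\bF$ which restricts to $\cH$. Condition~(a) of Main
Lemma~\ref{l.main} is Proposition~\ref{p.push}. The stratum $\bF_\nu$ is $M_{g,r}$
with $r=s+2n-\#\nu$. Over it, a point of $\cN\times\cN$ is a conjugacy class of
homomorphisms to $G\times G$ from the fundamental group of the curve with $r$
punctures. So Condition~(b) is Corollary~\ref{c.stab} with $G'=G\times G$ and
$k=2j$.
\end{proof}

Two commuting elements of $G$ define a map from a torus to $BG$, and hence a class
in $H_2(G,\Z)$. Let $H_2(G;c,e)$ be the quotient of $H_2(G,\Z)$ by the classes of
the commuting pairs $(t,z)$ such that $t$ lies in some $c_i$ or $e_k$. When the
base curve varies, the classification in large genus by such homology classes is
due to Livingston \cite{Li}, Dunfield and Thurston \cite{DT}, and Catanese,
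L\"onne and Perroni \cite{CLP}. Proposition~\ref{p.push} carries it over to a
fixed curve.

\begin{thm}\label{t.comp}
Let $n\geq1$ and $g\geq3(|G|^2+2)$. Suppose that the product of all the classes
$c_i,e_k$ is trivial in $G/[G,G]$. Then $\cH$ has exactly $\#H_2(G;c,e)$
irreducible components.
\end{thm}

\begin{proof}
By Proposition~\ref{p.push} we have to count the orbits of $\PMod_{g,n+s}$. Fix
principal $G$-bundles with the prescribed monodromies on $n+s$ circles. By the
hypothesis they bound a $G$-surface $S_1$ of some genus. Given a $G$-surface $S$
of genus $g$ with this boundary, glue it to the mirror image of $S_1$ and let
$\varepsilon(S)\in H_2(G,\Z)$ be the class obtained.

The map $\varepsilon$ is injective on isomorphism classes, by
Lemma~\ref{l.tubes}(iii) and the last statement of Proposition~\ref{p.torus}. It
is also surjective. Indeed, take the connected sum of $S_1$ with a closed surface
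representing a given class. Then adjust the genus by adding trivial tori, or by
removing them with Lemma~\ref{l.tubes}(i).

The orbits of $\PMod_{g,n+s}$ are these isomorphism classes modulo the
automorphisms of the boundary bundles. On a circle with monodromy $t$, an
automorphism is an element $z$ of the centralizer of $t$. Regluing by it changes
$\varepsilon$ by the class of the pair $(t,z)$, up to sign.
\end{proof}

\begin{cor}\label{c.simple}
Let $d\geq2$, let $n>0$ be even and let $j<n$. If $g\geq((d!)^2+2)(2j+3)$, then
$H^j(Y^{(n)}-\Delta)\to H^j(\cH^0_{d,n}(Y))$ is an isomorphism.
\end{cor}

\begin{proof}
The group $H_2(S_d,\Z)$ is trivial for $d\leq3$, and is generated by the class of
the pair $((12),(34))$ for $d\geq4$. So the ordered Hurwitz space is connected.
Apply Theorem~\ref{t.genus} and take invariants under $S_n$.
\end{proof}

\begin{rem}\label{r.top}
\emph{The range $j<n$ cannot be enlarged.} Suppose that $g\geq(|G|^2+2)(2n+1)$ and
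let $N$ be the degree of $Z\to F_n(U)$. We have $N>1$ by Proposition~\ref{p.push}
and Lemma~\ref{l.tubes}(i),(ii). The Euler characteristic $\chi(F_n(U))$ is
nonzero and has sign $(-1)^n$. The space $F_n(U)$ has the homotopy type of a
complex of dimension $n$ if $D\neq\emptyset$, and of dimension $n+1$ otherwise.
Comparing Euler characteristics we obtain
\[
\dim H^n(Z)\ \geq\ \dim H^n(F_n(U))+(N-1)\,|\chi(F_n(U))|.
\]
Equality holds if $D\neq\emptyset$. In that case all Betti numbers of $Z$ are
determined by $N$ and by those of $F_n(U)$.
\end{rem}

\begin{rem}\label{r.lin}
\emph{The genus must grow at least linearly with $j$.} Let $d=2$, let $g\geq2$ and
let $n$ be even. The covering $\cH^0_{2,n}(Y)$ is pulled back from the squaring
map $\mathrm{Pic}^{n/2}Y\to\mathrm{Pic}^nY$. So its cohomology contains that of
$Y^{(n)}-\Delta$ with coefficients in the rank one system $L$ given by a character
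of order $2$ of $H_1(Y,\Z)$. The cohomology of $Y^{(n)}$ with coefficients in $L$
is $\bigwedge^nH^1(Y,L)$. Every effective divisor is uniquely a sum $M+2E$ with $M$
reduced. Hence the weight Euler characteristics of $H_c^*(Y^{(n)}-\Delta,L)$ have
generating series
\[
(1-wt)^{2g-2}(1-t^2)(1-w^2t^2)(1-wt^2)^{-2g},
\]
where $w$ records the weight and $t$ records $n$. For even $n$ the coefficient of
$w^nt^n$ is $\binom{2g-2}{n}-\binom{2g-2}{n-2}$, which is negative if
$g<n\leq2g$. Then weight $n$ occurs in some $H^i_c$ with $i$ odd, and therefore
$i>n$. Take $n\in\{g+1,g+2\}$. By Poincar\'e duality the conclusion of
Corollary~\ref{c.simple} fails in some degree $j<n$, and so $j\leq g+1$.
\end{rem}

\section{The case $Y=\PP^1$}\label{s.line}

\begin{block}\label{b.LL}
We recall the theorem of Landesman and Levy which replaces
Section~\ref{s.stab}. Let $R$ be a finite rack with components
$R_1,\ldots,R_v$. We need only the case where $R$ is a disjoint union of conjugacy
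classes of a group, repetitions being allowed, with the operation of conjugation.
Consider the space of configurations in $\mathbb{C}$ with $n_l$ unordered points
of color $l$, for $l=1,\ldots,v$. Let $\mathrm{CHur}^R_{n_1,\ldots,n_v}$ be its
covering whose fiber consists of the tuples which generate $R$ and have an entry
of $R_l$ at each point of color $l$. Let $R/R_1$ be the rack of orbits of $R$
under the action of $R_1$.

By \cite[Theorem~1.4.6]{LL2} there are constants $I$ and $J$, depending only on
$\#R_1$ and on the largest order of an element of $R_1$ acting on $R$, with the
following property. If $n_1>Ik+J$, then the map from any component of
$\mathrm{CHur}^R_{n_1,\ldots,n_v}$ to the corresponding component of
$\mathrm{CHur}^{R/R_1}_{n_1,\ldots,n_v}$ is an isomorphism on $H_k$. If $R_1$ acts
transitively on every $R_l$, the target is the colored configuration space itself.
\end{block}

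\begin{thm}\label{t.line}
There is a constant $C(G)$ with the following property. Let $Y=\PP^1$ and suppose
that $c_1=\cdots=c_n=e_1=\cdots=e_{s-1}=c$, the class $e_s$ being arbitrary. Let
$j<n$ and $s\geq C(G)(j+1)$. Then for every component $Z$ of $\cH$ the map
$H^j(F_n(U))\to H^j(Z)$ is an isomorphism.
\end{thm}

\begin{proof}
Let $z_s=\infty$ and let $B$ be the space of unordered sets of $s-1$ points of
$\mathbb{C}$. The Hurwitz spaces of the complements of these sets form a covering
$\bH\to\bF$. Condition~(a) of Main Lemma~\ref{l.main} holds by
Proposition~\ref{p.line}, if $s\geq s_0(G)$.

Let $\#\nu<n$. The stratum $\bF_\nu$ is a colored configuration space, with $s-1$
points of the first color and one point of each of $2n-\#\nu$ further colors. To
each color we attach a conjugacy class of $G\times G$. We take $c\times c$ for the
first color and for each matched pair. We take $c\times\{1\}$ for the unmatched
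points of the first configuration, and $\{1\}\times c$ for those of the second.
Let $R$ be the disjoint union of these classes. They generate $G\times G$, so they
are the components of $R$.

A pair of epimorphisms representing a point of $\cN\times\cN$ gives a tuple with
entries in $R$. The group generated by this tuple projects onto both factors and
contains an element of $c\times\{1\}$. Since $c$ generates $G$, this group is
$G\times G$. So the tuple generates $R$. Thus every component $Z'$ of
$\bH\times_B\bH$ over $\bF_\nu$ is finitely covered by a component of
$\mathrm{CHur}^R_{s-1,1,\ldots,1}$.

The class $R_1=c\times c$ acts transitively on $c\times\{1\}$ and on
$\{1\}\times c$. It also acts transitively on $c\times c$, because conjugating
$(x,y)$ by $(u,y)$ gives $(x^u,y)$, and similarly for the second coordinate. The
constants $I,J$ of \ref{b.LL} are bounded in terms of $G$. If $s-1>2jI+J$, then
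the component covering $Z'$ has the cohomology of $\bF_\nu$ in degrees $\leq2j$,
and hence so does $Z'$. This is Condition~(b).
\end{proof}

\section{Simple coverings over finite fields}\label{s.fq}
Let $d\geq3$ and let $q$ be a power of a prime $p>d$. Let $Y$ be a smooth,
projective, geometrically connected curve of genus $g$ over $\Fq$. Let $D$ be a
reduced effective divisor of degree $s\geq0$ on $Y$, and let $n\geq1$ be such that
$n+s$ is even. Denote by $A_n$ the number of reduced effective divisors $M$ of
degree $n$ on $Y$ which are disjoint from $D$. Denote by $N_n$ the number of
isomorphism classes of degree $d$ coverings of $Y$ over $\Fq$, with geometric
monodromy group $S_d$, which are simply branched exactly along $D+M$ for some
such $M$.

\begin{thm}\label{t.count}
Suppose that $g\geq((d!)^2+2)(2n+1)$, or that $Y=\PP^1$ and $s\geq C(S_d)\,n$. Then
\[
|N_n-A_n|\ \leq\ (2\cdot d!)^{2g+s+2n}\,q^{n/2}.
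\]
\end{thm}

\begin{proof}
Over $\mathbb{C}$ the ordered Hurwitz space is connected. In the first case this
follows from Theorem~\ref{t.comp}. In the second case, by
Proposition~\ref{p.line}, it suffices to see that $\PMod_{0,n+s}$ is transitive on
$\cN$. The full braid group is transitive by \cite{Hu}. The normal form
$((12),\ldots,(12),(13),(13),\ldots,(1d),(1d))$ is fixed by the cubes of all the
standard generators, so its stabilizer maps onto $S_{n+s}$. Hence the pure braids
are transitive as well.

Lift $(Y,D)$ to the Witt vectors of $\Fq$, and let $\mathcal{C}$ be the smooth
scheme which parametrizes the divisors $M$. Our coverings are tame, their
monodromy group has order prime to $p$, and they have no automorphisms. So they
have a fine moduli scheme, finite and \'etale over $\mathcal{C}$ \cite{We}. The
direct image of its constant sheaf is $\Q_\ell\oplus\cM$, with $\cM$ self-dual.
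The ordered configuration scheme is the complement of a relative normal crossing
divisor in a smooth proper scheme. Therefore $\cM$ has the same cohomology on the
geometric special and generic fibers (cf. \cite[Proposition~7.7]{EVW}).

By Theorem~\ref{t.genus} or Theorem~\ref{t.line}, after taking $S_n$-invariants,
this cohomology vanishes in degrees $<n$. By Poincar\'e duality
$H^i_c(\mathcal{C}_{\overline{\mathbb{F}}_q},\cM)=0$ for $i>n$. The trace formula
and Deligne's bound \cite{De2} give
\[
|N_n-A_n|\ \leq\ q^{n/2}\sum_i\dim H^i_c(\mathcal{C}(\mathbb{C}),\cM).
\]
The rank of $\cM$ is at most $(d!)^{2g+s+n}$. The complex curve $Y-D$ is the union
of an open disc, at most $2g+s$ open arcs and at most one point. Sort the
configurations by the number of points in each piece, and by the coincidences
among the real parts of the points in the disc. This divides
$\mathcal{C}(\mathbb{C})$ into at most
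$2\binom{n+2g+s}{n}2^{n-1}\leq2^{2g+s+2n}$ open cells. The sum above is at most
the number of cells times the rank.
\end{proof}

\begin{rem}
Take $n$ as large as the theorem allows, so that $2g+s$ is bounded by a multiple
of $n$ depending only on $d$. Given $\epsilon>0$, the error is then at most
$q^{(1/2+\epsilon)n}$, once $q$ exceeds a bound depending only on $d$ and
$\epsilon$. This holds for each individual curve $Y$ and divisor $D$, with no
averaging over either.
\end{rem}

\end{document}
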